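\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bn}{\mathbf n}
\newcommand{\sm}{\mathsf m}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[An exponential bound for cubic NLS on $\R^2\times\T$]{An exponential spacetime bound for the defocusing cubic Schr\"odinger equation on waveguides $\R^2\times\T$}
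\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on the product of the plane with a flat two-dimensional torus, where it is both mass-critical and energy-critical. We prove that every $H^1$ solution scatters, and that its scattering norm is at most $\exp((2+L)^C)$, where $L$ is the energy plus half the mass. No arithmetic condition is imposed on the torus. For the square torus, scattering was known through a compactness argument which gives no explicit bound. Our proof is direct. It rests on bilinear virial estimates, on the persistence of gaps in the frequency distribution, and on a count of nested time intervals.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R^2/\Gamma$, where $\Gamma$ is an arbitrary lattice. We study the initial value problem
\begin{equation}\label{nls}
(i\partial_t+\Delta_{x,y})u=F(u):=|u|^2u,\qquad u(0)=u_0\in H^1(\R^2_x\times\T_y).
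\end{equation}
The flow preserves the mass $M(u)=\|u\|_2^2$ and the energy $E(u)=\frac12\|\nabla u\|_2^2+\frac14\|u\|_4^4$, hence also the full energy $L(u)=\frac12M(u)+E(u)$.

The equation has two scaling limits. Solutions concentrated near a point follow the energy-critical equation on $\R^4$. Solutions spread out in $x$ follow a mass-critical resonant system on $\R^2$. Hani and Pausader \cite{HP} identified this structure for the quintic equation on $\R\times\T$. Zhao \cite{Z} proved that all solutions of \eqref{nls} on the square torus scatter, provided that the resonant system does. Yang and Zhao \cite{YZ} then proved this hypothesis by the method of Dodson \cite{D}. Together, these papers show that
\[
\Lambda(L)=\sup\{\|u\|_{Z}:L(u)\le L\},\qquad \|u\|_Z^4=\sum_{N\ge1}N^2\|P_Nu\|_{L^4_{t,x,y}}^4,
\]
is finite for every $L$. Both argue by contradiction and compactness, and neither estimates $\Lambda$. The proof in \cite{Z} also relies on the theorem of Ryckman and Visan \cite{RV} on $\R^4$, whose bound is of tower type. For radial solutions on $\R^4$, Tao \cite{T05} obtained an exponential bound.

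Our main result is an exponential bound on the waveguide, for all data and all flat tori. The space $V^1$ is defined in Section 2. It controls the Strichartz norms of $u$ and $\nabla u$.

\begin{theorem}\label{main}
There is $C=C(\Gamma)$ with the following property. For every $u_0\in H^1(\R^2\times\T)$, problem \eqref{nls} has a unique global solution in $C_tH^1\cap L^{8/3}_tL^8_xL^\infty_y$, and
\[
\|u\|_{L^{8/3}_tL^8_xL^\infty_y(\R\times\R^2\times\T)}+\|u\|_{V^1(\R)}+\|u\|_{Z(\R)}\le\exp\big((2+L(u_0))^C\big).
\]
Moreover, there are $u_\pm\in H^1$ with $\|u(t)-e^{it\Delta}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.
\end{theorem}

\noindent\emph{Remark.} In particular $\Lambda(L)\le\exp((2+L)^C)$. The proof uses none of the large data theorems quoted above. It also gives an exponential bound for the resonant system of \cite{Z,YZ}, which is the case $\omega_0=0$, $e=0$ of Proposition \ref{large}. The natural stronger statement is that $\Lambda$ grows polynomially. We neither prove nor disprove this.

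\medskip
\noindent\textbf{The method.} In each of the two regimes we go through the dyadic scales one at a time, and keep a Morawetz-type norm small at all the scales already visited. The main step is a gap lemma. If at \emph{one} time of an interval the solution has almost nothing near the current scale, then the smallness passes to the next scale. Otherwise we cut the interval into polynomially many pieces. A chain of nested intervals has a common time, and at that time only polynomially many scales are occupied. Hence the total number of intervals is at most exponential.

Two further difficulties come from the torus. The cubic resonances are not bounded on $L^2(\T)$, so at large scales we work with values in $H^1(\T)$, where momentum is not conserved. We deal with this by writing the nonlinearity as a self-adjoint potential on $H^1(\T)$. Also, an irrational torus has near-resonances at infinitely many scales. We show that only polynomially many of them matter.

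Several ingredients are borrowed. Nested intervals appear in the radial theory of Bourgain \cite{B99} and Tao \cite{T05}. Section 5 adapts the frequency-localized interaction Morawetz inequality of \cite{CKSTT,RV} and the long-time Strichartz estimates of Dodson and Visan \cite{D,V}. The virial identity is due to Planchon and Vega \cite{PV}; see also \cite{CGT}. The idea of propagating bilinear bounds by frequency-localized versions of such identities is found in Ifrim--Tataru \cite{IT} and Su--Zhao \cite{SZ}. The work closest to Section 6 is that of Wang \cite{W}, who combines the identity with a modified energy to reprove Dodson's theorem and extend it to finite Hamiltonian systems. Mixed norms on product spaces go back to \cite{TV}, and the normal form in Section 7 follows \cite{HP,Z}.

\medskip
\noindent\textbf{Organization.} Section 2 fixes notation. Section 3 contains the linear estimates and the local theory, and Section 4 the virial estimates. Sections 5 and 6 treat the Euclidean scales and the large scales. Section 7 joins them.

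\section{Notations and function spaces}

All constants $c,C$ and all implicit constants depend only on $\Gamma$. The torus carries its normalized measure, and $e_j=e^{ij\cdot y}$, $j\in\Gamma^*$, are its characters. For a solution $u$ we put $A=2+L(u)$, so that $\|u(t)\|_{H^1}^2\ls A$.

Fix a smooth radial $\chi$ with $0\le\chi\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$. For dyadic $N\ge1$ let $P_{\le N}=\chi(D_{x,y}/N)$, and let $P_{\le N}=0$ for $N<1$. Put $P_N=P_{\le N}-P_{\le N/2}$ and $P_{>N}=1-P_{\le N}$, and write $u_N,u_{\le N},u_{>N}$ accordingly. These operators are convolutions with measures of bounded mass.

We write $\|\cdot\|_{q,r,p}$ for the norm of $L^q_tL^r_xL^p_y$, and set
\[
W=L^{8/3}_tL^8_xL^\infty_y,\qquad Y=L^4_tL^8_xL^2_y,\qquad \mathsf N=L^{4/3}_tL^{4/3}_xL^2_y+L^{8/5}_tL^{8/7}_xL^2_y .
\]
A pair $(q,r)$ is \emph{admissible} if $\frac1q+\frac1r=\frac12$ and $q>2$. For an interval $J$ let
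\[
\|u\|_{V^s(J)}=\|u\|_{L^\infty_tH^s}+\sup_{t_0<\dots<t_n}\Big(\sum_k\|e^{-it_k\Delta}u(t_k)-e^{-it_{k-1}\Delta}u(t_{k-1})\|_{H^s}^2\Big)^{1/2}.
\]
We use the embedding $V^2\subset U^p$, $p>2$, of \cite{HHK}. It says that a right-continuous $u\in V^s$ is a sum, with coefficients of $\ell^1$ norm $O(\|u\|_{V^s})$, of atoms $\sum_k1_{J_k}e^{it\Delta}f_k$, where the intervals $J_k$ are disjoint and $\sum\|f_k\|_{H^s}^p\le1$. The Strichartz estimates on $\R^2$ hold for Hilbert-valued functions, and $e^{it\Delta_y}$ is unitary. Hence, for admissible $(q,r)$ and $t_0\in J$,
\begin{equation}\label{str}
\|u\|_{q,r,2}\ls\|u\|_{V^0}\ls\|u(t_0)\|_2+\|(i\partial_t+\Delta)u\|_{\mathsf N}.
\end{equation}
The same holds for functions on $\R^2$ with values in any Hilbert space. Bernstein's inequality in $y$, applied to atoms with $p=4$, gives $\|u\|_Z\ls\|u\|_{V^1}$.

\begin{lemma}\label{env}
Let $0<\beta'<\beta$, $\delta>0$, and $0\le x_N\le X$ for $N\in2^{\mathbb Z}$. Suppose that
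\[
x_N\le\delta+\theta\sum_{M\ge N/16}\min(1,N/M)^\beta x_M\qquad(N_-\le N\le N_+).
\]
If $\theta$ is small in terms of $\beta,\beta'$, then $x_N\ls y_N:=\delta+X\big((N_-/N)^{100}+(N/N_+)^{\beta'}\big)$.
\end{lemma}

\begin{proof}
We have $x_N\le y_N$ outside $[N_-,N_+]$, and $\sum_{M\ge N/16}\min(1,N/M)^\beta y_M\ls y_N$. So the finite number $s=\sup x_N/y_N$ obeys $s\le1+C\theta s$.
\end{proof}

We also use the following \emph{counting principle}. Start from one interval, and at each of infinitely many steps either keep each current interval or cut it into at most $D$ pieces. If every chain of nested intervals is cut at most $n$ times, then the partition stabilizes and has at most $D^n$ members.

\section{Global Strichartz estimates and local well-posedness}

Put $h_N(t)=N^{-1/2}\|u_N(t)\|_{L^8_{x,y}}$. By Bernstein's inequality,
\begin{equation}\label{bern}
\|u_N(t)\|_{L^8_xL^\infty_y}\ls N^{3/4}h_N(t),\qquad h_N(t)\ls\|u(t)\|_{H^1},\qquad\int N^2h_N^4\,dt\ls N^3\|u_N\|_Y^4 .
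\end{equation}

\begin{lemma}\label{lin}
Let $\mathcal S$ be a set of dyadic numbers $N\ge N_0\ge1$, and suppose that $h_N\le\eta$ on $J$ for $N\in\mathcal S$. Then
\[
\Big\|\sum_{N\in\mathcal S}N^{3/4}h_N\Big\|_{L^{8/3}(J)}\ls\eta^{1/16}\|u\|_{V^1}^{15/16}+N_0^{-1/16}\|u\|_{V^1}.
\]
In particular $\|u\|_W\ls\|u\|_{V^1}$.
\end{lemma}

\begin{proof}
Let $G(t)=\sup_y|\sum_j\chi(j/2N)e^{ij\cdot y-it|j|^2}|$. Squaring the sum and applying Poisson summation gives
\[
G(t)^2\ls N^2\sum_{k\in\Gamma^*,\ |k|\ls N}\big(1+N\operatorname{dist}(2tk,\Gamma)\big)^{-10}.
\]
Thus $G(t)\ls|t|^{-1}$ for $|t|\le c/N$. On an interval $I$ of length $T\ge c/N$, a summand with $k\ne0$ has integral $O(N^{-1}(T+|k|^{-1}))$. Hence $\int_IG^2\ls N^3T$.

Let $k_N(t)=1_{|t|\ge c/N}G(t)/|t|$. Its $L^1([-1,1])$ norm is $O(N^{3/2}\log 2N)$, and
\[
|\{|t|\ge1:k_N(t)>\alpha\}|\ls\sum_{n\ge1}\min\big(1,N^3(\alpha n)^{-2}\big)\ls N^{3/2}/\alpha .
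\]
So $\|k_N\|_{L^{1,\infty}}\ls N^{7/4}$. The dispersive estimate on $\R^2$ and interpolation with $L^2$ give
\[
\|e^{it\Delta}P_N^2\|_{L^{8/7}\to L^8}\ls\min(N^3,|t|^{-3/2})+k_N(t)^{3/4}.
\]
The first term has $L^{5/4}_t$ norm $O(N^{7/5})$ and the second has $L^{4/3,\infty}_t$ norm $O(N^{21/16})$. By Young's inequalities, the $TT^*$ argument and duality, $e^{it\Delta}P_N$ maps $L^2$ boundedly into $N^{7/10}L^{5/2}_tL^8+N^{21/32}L^{8/3}_tL^8$. For a free solution we can therefore write $h_N=h_N'+h_N''$, with nonnegative summands, so that
\[
\Big(\sum_NN^2\|h'_N\|_{5/2}^{5/2}\Big)^{2/5}+\sup_NN^{3/4+1/16}\|h''_N\|_{8/3}\ls\|u\|_{V^1}.
\]
This property passes to atoms with $p=5/2$, hence to all of $V^1$.

The $h''_N$ give the second term of the lemma. For the first, put $b(t)=\sum_NN^2h_N'(t)^{5/2}$. Then
\[
\sum_{N\in\mathcal S}N^{3/4}h_N'\le\sum_NN^{3/4}\min(\eta,b^{2/5}N^{-4/5})\ls\eta^{1/16}b^{3/8}.\qedhere
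\]
\end{proof}

H\"older's inequality gives
\begin{equation}\label{tri}
\|f_1f_2f_3\|_{4/3,4/3,2}\le\|f_1\|_W\|f_2\|_W\|f_3\|_{\infty,2,2}.
\end{equation}
By \eqref{str}, \eqref{tri} and Lemma \ref{lin}, the Duhamel map is a contraction in $C_tH^1\cap W$ on any interval where the free solution is small in $W$. The usual local theory follows. There is a unique maximal solution, it conserves $M$ and $E$, and
\begin{equation}\label{VW}
\|u\|_{V^1(J)}\ls A^{1/2}(1+\|u\|_{W(J)}^2).
\end{equation}
If its $W$ norm is finite, it is global and scatters. It coincides with the solution of \cite{Z}, whose space $X^1$ embeds in $V^1$. So Theorem \ref{main} reduces to an a priori bound for $\|u\|_W$ on compact intervals.

\begin{corollary}\label{ref}
Let $u$ be a solution on $J$, and suppose that $N^3\|u_N\|_{Y(J)}^4\ls\eps\le1$ for $N_0<N\le2N_1$. Then
\[
\|u_{\le N_1}-u_{\le N_0}\|_{W(J)}\ls(\eps^c+N_0^{-c})(A+\|u_{\le N_1}\|_{V^1(J)}).
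\]
\end{corollary}

\begin{proof}
Let $\tau=\eps^{1/5}$. By \eqref{bern}, the frequencies with $N^2|J|<\tau$ contribute $O(\tau^{3/8}A^{1/2})$. The equation shows that $h_N$ has Lipschitz constant $O(AN^2)$. For the other frequencies, averaging over an interval of length $\tau N^{-2}$ therefore gives $h_N\ls A\tau+(\eps/\tau)^{1/4}\ls A\eps^{1/5}$. Now apply Lemma \ref{lin} to $u_{\le N_1}$.
\end{proof}

The last estimate concerns scalar functions on $\R^2$. Let $P_{\zeta,\lambda}=\chi((D_x-\zeta)/\lambda)$. We call $(\zeta,\lambda)$ a \emph{cell} if $\lambda\in2^{\mathbb Z}$ and $\zeta\in\frac\lambda2\mathbb Z^2$.

\begin{lemma}\label{inv}
Let $w\in C(J;L^2(\R^2))$ and $\|w\|_{V^0}\le1$. If $\|P_{\zeta,\lambda}w\|_{L^4_tL^8_x}\le\beta\lambda^{1/4}$ for all cells, then $\|w\|_{L^4_{t,x}}\ls\beta^c$.
\end{lemma}

\begin{proof}
We use two known estimates on $\R\times\R^2$. By \cite{MVV,BV}, for some $\theta>0$,
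\[
\|e^{it\Delta}f\|_4\ls\|f\|_2^{1-\theta}\Big(\sup_{Q\text{ square}}|Q|^{-1/2}\int_Q|\hat f|\Big)^\theta .
\]
By \cite{T03}, $\|e^{it\Delta}f\|_{7/2}\ls\|\hat f\|_\infty$ if $\hat f$ is supported in a unit square.

Let $\|f\|_2\le1$ and let $\eta$ be small. If $\|e^{it\Delta}f\|_4>\eta$, the first estimate gives a square $Q$ such that the restriction of $\hat f$ to $Q\cap\{|\hat f|\le\eta^{-C}|Q|^{-1/2}\}$ has $L^2$ norm at least $\eta^C$. Remove this piece and repeat, as in \cite{B98}. Up to an $L^4$ error $\eta$, the wave $e^{it\Delta}f$ becomes a sum of at most $\eta^{-C}$ waves $z_k$. Each $z_k$ has frequencies in a square of some side $\lambda_k$, and $\|z_k\|_4\ls1$, $\|z_k\|_{7/2}\ls\eta^{-C}\lambda_k^{-1/7}$.

Cut $J$ into at most $1+\eta^{-2}$ intervals on which $e^{-it\Delta}w$ stays within $\eta$ of its initial value. Replacing $w$ by a free wave on each of them produces an error which is $O(1)$ in $V^0$ and at most $\eta$ in $L^\infty_tL^2_x$. By interpolation with $L^{8/3}_tL^8_x$, it is $O(\eta^{1/3})$ in $L^4$. So $\|w-z\|_4\ls\eta^{1/3}$, where on each interval $z$ is a sum as above.

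A product $z_k\bar z_lz_m$ has frequencies in a ball of radius $O(\lambda)$, where $\lambda$ is the largest of the three sides. Its $L^{14/11}$ norm is $O(\eta^{-C}\lambda^{-1/7})$. Interpolation with $L^6_tL^3_x$ gives $\|P_{\zeta,\lambda}w\|_{14/3}\ls\beta^{4/7}\lambda^{1/7}$ for all cells. Hence
\[
\|z\|_4^4\ls\Big|\iint|z|^2z\bar w\Big|+\eta^{1/3}\|z\|_4^3\ls\eta^{-C}\beta^{4/7}+\eta^{1/3}\|z\|_4^3 .
\]
Take $\eta$ to be a small power of $\beta$.
\end{proof}

\section{Bilinear virial estimates}

In this section $f,g$ are functions on $J\times\R^2$ with values in Hilbert spaces, and $f^h=f(\cdot+h)$. Tensors carry the Hilbert--Schmidt norm unless we mention the projective (trace) norm. The two are comparable on tensors of rank at most two. For $\theta\in S^1$ let $f_\theta(s)=f(s\theta+\cdot\,\theta^\perp)$, regarded as an element of $L^2(\R)$. Define
\[
B(f,g)=\sup_h\|f^h\otimes\bar g\|_{L^2_t\dot H^{1/2}_x},\qquad
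\cD(f,g)=\sup_h\int_J\int_{S^1}\int_\R\|\partial_s(f^h_\theta\otimes\bar g_\theta)\|^2\,ds\,d\theta\,dt .
\]
Both $B$ and $\cD^{1/2}$ are translation-invariant seminorms in each argument. So convolutions with measures of bounded mass are harmless. Sobolev's inequality gives
\begin{equation}\label{sob}
\|f\|_{L^4_tL^8_x}^2\ls\|f\otimes\bar f\|_{L^2_t\dot H^{1/2}_x}.
\end{equation}
A \emph{weight} $\bn$ is the constant $1$ or a component of $(x-x')/|x-x'|$, for some $x'\in\R^2$. For a density $\mathfrak s$ put
\[
[\mathfrak s]=\int_J\sup_{\bn}\Big|\int\bn\,\mathfrak s\,dx\Big|\,dt .
\]

\begin{lemma}\label{ten}
\textup{(i)} $B(f,g)^2\ls\cD(f,g)$.

\textup{(ii)} If $f$ has frequencies $|\xi|\le2r$ and $g$ has frequencies $R/2\le|\xi|\le2R$, where $R\ge16r$, then
\[
R^{-1}B(f,g)^2\ls\sup_h\||f^h||g|\|_{L^2_{t,x}}^2\ls rR^{-2}\cD(f,g).
\]

\textup{(iii)} Let $\gamma=f_1\otimes\bar f_2$ and $\gamma'=f_3\otimes\bar f_4$ be $H^1$ functions of $x$. The smooth projection of $\gamma$ to frequencies $\gtrsim\kappa$ has $L^2_x$ norm $O(\kappa^{-1/2}\|\gamma\|_{\dot H^{1/2}})$ in the projective norm. If $Q$ is a bounded form in the four vectors, then for every weight
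\[
\Big|\int\bn\,Q(\nabla\gamma,\gamma')\,dx\Big|\ls\|Q\|\|\gamma\|_{\dot H^{1/2}}\|\gamma'\|_{\dot H^{1/2}}.
\]
\end{lemma}

\begin{proof}
(i) The Radon transform of $f\otimes\bar g$ is a partial trace of $f_\theta\otimes\bar g_\theta$. The partial trace is bounded in the projective norm, and $\partial_s(f_\theta\otimes\bar g_\theta)$ has rank at most two. Conclude by Plancherel's formula for the Radon transform.

(ii) Only the second inequality needs proof. By a smooth partition we may assume that $\hat g$ lives in a narrow sector. For $\theta$ in a fixed arc, $f_\theta\otimes\bar g_\theta$ then has $s$-frequencies $\gtrsim R$. Also $|f(s\theta+z\theta^\perp)|^2\ls r\|f_\theta(s)\|^2$ by Bernstein's inequality.

(iii) The difference $\gamma(x)-\gamma(x'')$ has rank at most two. So the seminorm given by $\iint\|\gamma(x)-\gamma(x'')\|^2|x-x''|^{-3}$, with the projective norm, is $O(\|\gamma\|_{\dot H^{1/2}})$. The same bound holds for $\bn\gamma$. This follows from $\int|\bn(x)-\bn(x'')|^2|x-x''|^{-3}dx''\ls|x-x'|^{-1}$ and Hardy's inequality. In any Banach space, the square of this seminorm dominates $\sum_\kappa\kappa\|\Delta_\kappa\gamma\|_{L^2}^2$, where $\Delta_\kappa$ are the homogeneous Littlewood--Paley projections. Both claims follow, the second by decomposing $\nabla\gamma$ and $\bn\gamma'$.
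\end{proof}

If $(i\partial_t+\Delta_x)f=F$, we define the \emph{sources} of the pair $(f,F)$ by
\[
\fm_f=2\Im\langle F,f\rangle,\qquad\fp_f=\Re\langle F,\nabla f\rangle-\Re\langle\nabla F,f\rangle .
\]
Put $\sm_f=\sup_t\|f(t)\|_2^2$. Clearly $\sm_f\le\|f(t_0)\|_2^2+[\fm_f]$ for any $t_0\in J$.

\begin{lemma}\label{vir}
Suppose that $f,\nabla f\in C_tL^2_x\cap L^4_{t,x}$ and $F,\nabla F\in L^{4/3}_{t,x}$, and likewise for $g$.

\textup{(i)} If $f$ and $g$ have frequencies $O(R)$, then
\[
\cD(f,g)\ls R\,(\sm_f+[\fm_f]+R^{-1}[\fp_f])(\sm_g+[\fm_g]+R^{-1}[\fp_g]).
\]

\textup{(ii)} If $\fp_f=-\nabla p+\fp'$ with $p,\nabla p\in L^1_{t,x}$, and $p_-$ is the negative part of $p$, then
\[
B(f,f)^2\ls\sm_f^{1/2}\|\nabla f\|_{L^\infty_tL^2_x}\big(\sm_f+[\fm_f]+\|p_-\|_{L^1_{t,x}}\big)+\sm_f[\fp'].
\]
\end{lemma}

\begin{proof}
By frequency truncation and Fatou's lemma, it suffices to compute with band-limited functions. The densities $\rho=|f|^2$ and $\pi=\Im\langle\nabla f,f\rangle$ satisfy
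\[
\partial_t\rho=-2\operatorname{div}\pi+\fm,\qquad\partial_t\pi_k=\tfrac12\partial_k\Delta\rho-2\partial_l\Re\langle\partial_kf,\partial_lf\rangle+\fp_k .
\]
Fix $\theta$ and integrate $\rho$ and $\theta\cdot\pi$ over the lines $x\cdot\theta=s$, keeping the same letters. Apart from the sources, the derivative of $\iint\operatorname{sgn}(s-s')(\pi_f(s)\rho_g(s')-\rho_f(s)\pi_g(s'))$ is
\[
\int\big(4\|\partial_sf_\theta\|^2\rho_g+4\rho_f\|\partial_sg_\theta\|^2-8\pi_f\pi_g+2\rho_f'\rho_g'\big)\,ds=4\int\|\partial_s(f_\theta\otimes\bar g_\theta)\|^2ds .
\]
Integrating in $\theta$ gives the identity of \cite{PV}. Namely, the derivative of
\[
\iint\frac{x-x'}{|x-x'|}\cdot\big(\pi_f(x)\rho_g(x')-\rho_f(x)\pi_g(x')\big)\,dx\,dx'
\]
is the time density of $\cD$, plus
\[
\iint\frac{x-x'}{|x-x'|}\cdot\big(\fp_f(x)\rho_g(x')-\fm_f(x)\pi_g(x')\big)\,dx\,dx',
\]
plus the same term with $f$ and $g$ exchanged. Integrate in time, with $f^h$ in place of $f$. This gives (i).

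In (ii) the pressure contributes $\iint p(x)\rho(x')|x-x'|^{-1}$, so its positive part can be discarded. For its negative part use Hardy's inequality $\int\rho(x')|x-x'|^{-1}dx'\ls\|f\|_2\|\nabla f\|_2$.
\end{proof}

Functions on $\R^2\times\T$ are regarded as $L^2_y$-valued. Conjugating by $e^{it\Delta_y}$, we may use Lemma \ref{vir} with $\Delta_{x,y}$ in place of $\Delta_x$. For a solution of \eqref{nls} we have $\fm=0$ and $p=\frac12\int|u|^4dy$. Therefore, on any interval,
\begin{equation}\label{mor}
\|u\|_Y^4\ls B(u,u)^2\ls A^2 .
\end{equation}

\section{Nonlinear analysis of the Euclidean scales}

\begin{proposition}\label{high}
There is a dyadic $N_0\le A^C$ such that every solution on a compact interval $I$ obeys $\|u\|_{W(I)}\le\exp(A^C)(1+\|u_{\le N_0}\|_{W(I)})$.
\end{proposition}

We take $\eps_1=A^{-C}$ and then $\eps=\eps_1^C$, with large exponents, and $N_0\simeq1/\eps$. Say that $J\subset I$ is \emph{$(N,\eps)$-small} if
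\[
M^3\|u_{>M}\|_{Y(J)}^4\le\eps\qquad\text{for all dyadic }1\le M\le N .
\]
Since $\|u_{>M}\|_Y\ls\|u_{>N}\|_Y$ for $M\ge N$, such an interval is a union of $O((M/N)^3)$ intervals which are $(M,\eps)$-small. By \eqref{mor} and subdivision, it suffices to prove $\|u\|_{W(I)}\le\exp(A^C)$ when $I$ is $(1,\eps)$-small and $\|u_{\le N_0}\|_{W(I)}\le\eps$. We assume this from now on.

\begin{lemma}\label{lts}
If $J$ is $(N,\eps_1)$-small, then $\|u_{\le N}\|_{V^1(J)}\ls A^{1/2}$ and $\|u_{\le N}\|_{W(J)}\ls A\eps_1^c$. If $J$ is $(N,\eps)$-small, then $\|u_{\le N}\|_{W(J)}\ls A\eps^c$.
\end{lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be the suprema of $\|u_{\le N}\|_{W(J)}$ and $\|u_{\le N}\|_{V^1(J)}$ over all $N$ and all $(N,\eps_1)$-small $J\subset I$. Both are finite. Write
\[
F(u)=F(u_{\le8N})+\sum_{M\ge16N}F_M,\qquad F_M=F(u_{\le M})-F(u_{\le M/2}).
\]
Each monomial of $F_M$ contains $u_M$. It is annihilated by $P_{\le N}$ if its other two factors are replaced by $u_{\le M/16}$. So we may assume that one of them is $O(A^{1/2}/M)$ in $L^\infty_tL^2$. Put $u_M$ in $L^4_tL^4_xL^2_y$ and the last factor in $W$, and use Bernstein's inequality from $L^1_y$ to $L^2_y$. On an $(M,\eps_1)$-small interval this gives
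\begin{equation}\label{hh}
N\|P_{\le N}F_M\|_{8/5,8/7,2}\ls(N/M)^2A^{1/2}\alpha\|u_M\|_{V^1}.
\end{equation}
Summing over $O((M/N)^3)$ subintervals costs $(M/N)^{15/8}$, and $15/8<2$. With \eqref{str}, \eqref{tri} and Corollary \ref{ref}, we obtain
\[
\beta\ls A^{1/2}(1+\alpha^2)+A^{1/2}\alpha\beta,\qquad\alpha\ls\eps_1^c(A+\beta).
\]
The same inequalities hold on initial segments of $I$. There $\alpha$ depends continuously on the right endpoint and starts from $0$. Hence $\beta\ls A^{1/2}$ and $\alpha\ls A\eps_1^c$. The last claim follows from Corollary \ref{ref}.
\end{proof}

Choose a dyadic $R\simeq(\eps_1/\eps)^{1/3}$ such that every $(N,\eps)$-small interval is $(RN,\eps_1)$-small. Put $K=R^2$.

\begin{lemma}[Gap lemma]\label{gap1}
Let $J$ be $(N,\eps)$-small. Suppose that, for some $t_0\in J$, we have $\|u_M(t_0)\|_{H^1}\le1/K$ whenever $N/K\le M\le KN$. Then $J$ is $(2N,\eps)$-small.
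\end{lemma}

\begin{proof}
\emph{Step 1: decay in the gap.} Let $N_*=RN$. Put $x_M=\|u_M\|_{V^1(J)}$ for $M\le N_*$, and $x_M=A^{1/2}$ for $M>N_*$. We have
\[
P_MF(u)=P_M\big(F(u_{\le8M})-F(u_{\le M/16})\big)+\sum_{M'\ge16M}P_MF_{M'} .
\]
Use \eqref{tri} for the first term and \eqref{hh} for the others. The terms with $M'>N_*$ sum, after subdivision, to $O((M/N_*)^2A\alpha)$. Thus, for $N/K\le M\le N_*/16$,
\[
x_M\ls K^{-1}+A^{1/2}\alpha\sum_{M'\ge M/16}\min(1,M/M')^2x_{M'} .
\]
Lemma \ref{env} gives $x_M\ls A^{1/2}(M/N_*)^{3/2}$ for $N/8\le M\le N_*$. For larger $M$ we subdivide and use Lemma \ref{lts}. For admissible $(q,r)$ this yields
\begin{equation}\label{dec}
\|u_M\|_{q,r,2}\ls\frac{A^{1/2}}{N_*}\begin{cases}(M/N_*)^{1/2},&N/8\le M\le N_*,\\(M/N_*)^{3/q-1},&M>N_*.\end{cases}
\end{equation}
Let $h=u_{>N}$, $l=u_{\le N}$ and $\sigma=A\eps^c+R^{-1}$. Then
\begin{equation}\label{hb}
\|l\|_W\ls\sigma,\qquad\|u_{>N/8}\|_{\infty,2,2}+\|h\|_{4,4,2}\ls A^{1/2}N_*^{-1},\qquad\||h|^3\|_{8/5,8/7,1}\ls AN_*^{-2}.
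\end{equation}
For the last bound, expand $F(h)$ and group the terms by their middle frequency $M$. Put the highest factor in $L^\infty_tL^2$, the middle one in $L^4_tL^4_xL^2_y$ and the lowest in $W$. The result is $O(AN_*^{-2}(M/N_*)^{1/2})$ if $M\le N_*$. If $M>N_*$ it is $O(AM^{-2}(M/N_*)^{15/8})$, after subdivision.

\emph{Step 2: the sources of $h$.} Put $\Theta=\sigma A^{3/2}N_*^{-2}$. We have
\[
(i\partial_t+\Delta)h=F^1+F^2,\qquad F^1=F(l+h)-F(l),\qquad F^2=P_{>N}F(l)-P_{\le N}F^1 .
\]
The term $F^1$ is the real gradient in $h$ of $G=G_2+G_3+G_4$, where
\[
G_2=\tfrac12|l|^2|h|^2+(\Re h\bar l)^2,\qquad G_3=|h|^2\Re h\bar l,\qquad G_4=\tfrac14|h|^4 .
\]
Hence $\Re(F^1\bar h)=2G_2+3G_3+4G_4$, and $\Re(F^1\nabla\bar h)=\nabla G+O(|\nabla l|(|h|^3+|h|^2|l|))$. So the momentum source of $F^1$ is $-\nabla p+\fp'$, where
\[
p=\int(2G_4+G_3)\,dy\ge-\frac12\int|h|^2|l|^2dy,\qquad|\fp'|\ls\int|\nabla l|(|h|^3+|h|^2|l|)\,dy .
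\]
Its mass source is $O(\int(|h|^3|l|+|h|^2|l|^2)\,dy)$. By \eqref{hb}, the contribution of $F^1$ satisfies
\begin{equation}\label{src}
[\fm]+\|p_-\|_{L^1}+N^{-1}[\fp']\ls\Theta .
\end{equation}

Next, $P_{>N}F(l)=P_{>N}(F(l)-F(u_{\le N/8}))$ and $|F^1|\ls|l|^2|h|+|h|^3$. So \eqref{tri}, \eqref{hb} and Bernstein's inequality give $\|F^2\|_{\mathsf N}\ls\sigma A/N_*$. Both summands in this $\mathsf N$ norm have frequencies $O(N)$.

Consider the pairing of $F^2$ with $u_M$ or $\nabla u_M$ against a weight $\bn$. If $M\gg N$, only $x$-frequencies $\simeq M$ of $u_M$ survive the integration in $y$. Then $\bn$ may be projected to frequencies $\simeq M$. By homogeneity this projection has $L^{r'}$ norm $O(M^{-2/r'})$. Bernstein's inequality from $L^{r'}_x$ to $L^\infty_x$ for $F^2$ thus gains $(N/M)^{2/r'}\le(N/M)^{3/2}$, for $r=4$ or $8$. By \eqref{dec}, the sources of $F^2$ obey
\[
[\fm]+N^{-1}[\fp]\ls\|F^2\|_{\mathsf N}\sum_{M>N}(N/M)^{1/2}\big(\|u_M\|_{4,4,2}+\|u_M\|_{8/3,8,2}\big)\ls\Theta .
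\]
We add this $\fp$ to $\fp'$. Then \eqref{src} holds for the whole equation of $h$.

\emph{Step 3: conclusion.} By hypothesis $\|h(t_0)\|_2^2\ls A(KN)^{-2}\le\Theta$. So $\sm_h\ls\Theta$, and trivially $\sm_h\ls AN^{-2}$. Lemma \ref{vir}(ii) and \eqref{sob} give
\[
N^3\|h\|_Y^4\ls N^3A^{1/2}\Theta^{3/2}\ls A^3\sigma^{3/2}\eps/\eps_1 .
\]
This is much smaller than $\eps$ when $\eps$ is a high power of $\eps_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
We go through $N=1,2,4,\dots$, keeping a partition of $I$ into $(N,\eps)$-small intervals. If an interval $J$ is not $(2N,\eps)$-small, we cut it into $O(1)$ intervals that are. In that case Lemma \ref{gap1} shows that for \emph{every} $t\in J$ there is $M\in[N/K,KN]$ with $\|u_M(t)\|_{H^1}>1/K$. For a given $t$ this happens for $O(AK^2\log K)$ values of $N$.

By the counting principle we end with at most $\exp(A^C)$ intervals, each $(N,\eps)$-small for all $N$. On each of them $\|u\|_W\ls1$, by Lemma \ref{lts} and Fatou's lemma.
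\end{proof}

\section{Nonlinear analysis of the large scales}

\subsection{The nearly resonant system}
Let $H=H^1(\T)$ and $H^s=H^s(\T)$, with $s=3/4$. A \emph{quadruple} is $(j_1,j_2,j_3,j_4)\in(\Gamma^*)^4$ with $j_4=j_1-j_2+j_3$. Its resonance function is
\[
\omega=|j_4|^2-|j_1|^2+|j_2|^2-|j_3|^2=2(j_1-j_2)\cdot(j_3-j_2).
\]
Fix $\omega_0\in[0,1]$. Put $\psi=e^{-(\omega/\omega_0)^2}$, which means $1_{\omega=0}$ if $\omega_0=0$. Summing over quadruples, define
\[
\cF(a)=\sum\psi e^{it\omega}a_{j_1}\bar a_{j_2}a_{j_3}e_{j_4}.
\]
For $\omega_0>0$ this is a Gaussian average of $e^{-i\tau\Delta_y}F(e^{i\tau\Delta_y}a)$ over $\tau$, centered at $t$. So $\langle\cF(a),a\rangle_{L^2}\ge0$, also for $\omega_0=0$ by a limit, and $\cF$ is one quarter of the real $L^2$ gradient of this quartic form.

\begin{lemma}\label{alg}
We have $\sum e^{-|\omega|}|a_{j_1}b_{j_2}c_{j_3}d_{j_4}|\ls\|a\|\|b\|\|c\|\|d\|$, where any two of the norms are taken in $L^2$ and the other two in $H^s$.
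\end{lemma}

\begin{proof}
By symmetry we may assume that each of the pairs $(a,b)$ and $(c,d)$ contains one $H^s$ factor. Put $k=j_1-j_2$. The terms with $k=0$ are handled by Cauchy--Schwarz. For $k\ne0$ use the strips $n\le2k\cdot j<n+1$. They have bounded width, so $\sum\langle j\rangle^{-2s}\ls1$ over any translate of one of them. Hence the sums of $|a_{j+k}b_j|$ over the strips have $\ell^2_{k,n}$ norm $O(\|a\|\|b\|)$, and similarly for $(c,d)$. If $j_2$ and $j_3$ lie in the strips $n$ and $n'$, then $|\omega|\ge|n-n'|-1$. Apply Cauchy--Schwarz again.
\end{proof}

In particular $\|\cF(a)\|_H\ls\|a\|_H\|a\|_{H^s}^2$. With $w_i=1+|j_i|^2$, define
\[
Q_0(a,b,c,d)=\sum\psi e^{it\omega}a_{j_1}\bar b_{j_2}c_{j_3}\bar d_{j_4},\qquad
Q_1(a,b,c,d)=\sum\frac{4w_1w_4\,\psi e^{it\omega}}{w_1+w_2+w_3+w_4}a_{j_1}\bar b_{j_2}c_{j_3}\bar d_{j_4}.
\]
The quotient $4w_1w_4/\sum w_i$ is at most $2\sqrt{w_1w_4}$. So both forms satisfy
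\begin{equation}\label{herm}
\overline{Q(a,b,c,d)}=Q(d,c,b,a),\qquad|Q(a,b,c,d)|\ls\|a\|_H\|b\|_{H^s}\|c\|_{H^s}\|d\|_H .
\end{equation}
We have $\langle\cF(a),d\rangle_{L^2}=Q_0(a,a,a,d)$. Define $\cG$ by $\langle\cG(a),d\rangle_H=Q_1(a,a,a,d)$. Symmetrizing in $j_1,j_3$ shows that $\cG$ has the coefficients of $\cF$ multiplied by $1-\omega/\sum w_i$. Since $|\omega|\psi\ls\omega_0e^{-|\omega|}$,
\begin{equation}\label{FG}
\|\cF(a)-\cG(a)\|_H\ls\omega_0\|a\|_H^3 .
\end{equation}

In the rest of this section, functions of $(t,x)$ take values in $H$ unless stated otherwise, and $P_r,P_{\le r}$ act on $x$ only.

\begin{proposition}\label{large}
For $A\ge2$ there is $\delta\ge A^{-C}$ with the following property. Let $I$ be compact, and let $v\in C(I;L^2_x)\cap L^4_{t,x}$ satisfy
\[
(i\partial_t+\Delta_x)v=\cF(v)+e,\qquad\sup_t\|v(t)\|_2^2\le A,\qquad(\|e\|_{4/3}+\omega_0\|v\|_4^3)(1+\|v\|_4)\le\delta .
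\]
Then $\|v\|_{L^4(I\times\R^2)}\le\exp(A^C)$. The constants do not depend on $\omega_0$.
\end{proposition}

Let $\mu_t=\|\hat v(t,\xi)\|_H^2\,d\xi$, with the unitary Fourier transform, and put
\[
\cZ(\zeta,\lambda,J)=\lambda^{-1}\big\|P_{\zeta,\lambda}v\otimes\overline{P_{\zeta,\lambda}v}\big\|^2_{L^2_t\dot H^{1/2}_x(J\times\R^2;\,H^s\otimes\overline{H^s})}.
\]
Let $\eps=A^{-C}$, with a sufficiently large exponent. We call $J$ \emph{$\lambda$-good} if $\cZ(\zeta,\lambda',J)\le\eps$ for all cells $(\zeta,\lambda')$ with $\lambda'\ge\lambda$.

\begin{lemma}[Gap lemma]\label{gap2}
There is $C_1$ with the following property. Let $J$ be $\lambda$-good and $\zeta\in\R^2$. Let $R\ge1/\eps$ be dyadic, $K=R^{C_1}$ and $\delta\le1/K$. Then $\cZ(\zeta,\lambda/2,J)\ls A^2$. Moreover,
\[
\cZ(\zeta',\lambda/2,J)\le\eps\qquad\text{for }|\zeta'-\zeta|\le R\lambda/2,
\]
provided that one of the following holds for some $t_0\in J$:

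\textup{(a)} $\mu_{t_0}\{|\xi-\zeta|\le K\lambda\}\le1/K$;

\textup{(b)} $\mu_{t_0}\{\lambda/K\le|\xi-\zeta|\le K\lambda\}\le1/K$, and no quadruple with all $|j_i|\le R^{200}$ has $\lambda^2/K\le|\omega|\le K\lambda^2$.
\end{lemma}

\subsection{Two multilinear estimates}
By a Galilean transformation and the mass-critical scaling we take $\zeta=0$ and $\lambda=1$. The scaling replaces the phases $e^{it\omega}$ by $e^{it\tilde\omega}$, $\tilde\omega=\omega/\lambda^2$, and leaves $\psi$ unchanged. For dyadic $r\ge1$ put
\[
\mathcal E_r=[\fm_{v_r}]+r^{-1}[\fp_{v_r}],\qquad\nu_r^2=\sm_{v_r}+\mathcal E_r,\qquad\nu_*=\sup_r\nu_r ,
\]
with the inner product of $H$. By \eqref{FG}, we may compute $\mathcal E_r$ with $\cG(v)$ in place of $\cF(v)+e$, at a cost $O(\delta)$. Lemmas \ref{ten} and \ref{vir}(i) give
\begin{equation}\label{bil}
\begin{gathered}
B(v_r,v_{r'})\ls r^{1/2}\nu_r\nu_{r'}\quad(r\le r'),\qquad B(v_{\le r},v_{\le r})\ls r^{1/2}\nu_*^2,\\
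\sup_h\||v_r^h||v_{r'}|\|_{L^2_{t,x}}\ls(r/r')^{1/2}\nu_r\nu_{r'}\quad(16r\le r').
\end{gathered}
\end{equation}
Let $\Lambda\ge2^{10}$ be dyadic. Let $\cT$ be $\cG$ with the inner product of $H$, or $\cF$ with that of $L^2$. Besides $\fm$ and $\fp$, we attach to a pair $(f,F)$ the source $\fk=\Im\langle F,\Delta f\rangle$.

\medskip
\noindent\emph{Near interactions.} Let $\varphi$ be $P_r$, $P_{\le r}$ or the identity. For $z$ with frequencies $|\xi|\le3\Lambda r$, each of the densities $\fm$, $r^{-1}\fp$, $r^{-2}\fk$ of the pair $(\varphi z,\varphi\cT(z))$ has the form $\fB(z,z,z,z)$. Here $\fB$ is real-quadrilinear and
\begin{equation}\label{near}
[\fB(f_1,f_2,f_3,f_4)]\ls\Lambda^Cr^{-1}\|f_3\otimes\bar f_2\|_{L^2_t\dot H^{1/2}_x(H^s\otimes\overline{H^s})}B(f_1,f_4).
\end{equation}
Indeed, with $k=\xi_3-\xi_2$, each of these densities equals
\[
\Im\int\mathfrak a(k,\xi_1,\xi_4)\,Q\big(\hat z(\xi_1),\hat z(\xi_2),\hat z(\xi_3),\hat z(\xi_4)\big)e^{ix\cdot(k+\xi_1-\xi_4)}\,d\xi_1\cdots d\xi_4
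\]
for a \emph{real} symbol $\mathfrak a$ which is smooth at scale $r$. By \eqref{herm} we may replace $\mathfrak a$ by $\frac12(\mathfrak a(k,\xi_1,\xi_4)-\mathfrak a(-k,\xi_4,\xi_1))$. This vanishes when $k=0$ and $\xi_1=\xi_4$, so it equals $r^{-1}(k\cdot\mathfrak a_1+(\xi_1-\xi_4)\cdot\mathfrak a_2)$. Cut off at size $O(\Lambda r)$, the $\mathfrak a_i$ are Fourier transforms of measures of mass $O(\Lambda^C)$. So $\fB$ is an average of translated forms in the pairs $f_3\otimes\bar f_2$ and $f_1\otimes\bar f_4$, with a derivative on one pair. The functions $f_2$ and $f_3$ are always translated together. Now \eqref{near} follows from Lemma \ref{ten}(iii).

\medskip
\noindent\emph{Far interactions.} Let $z=P_{\zeta,\Lambda r}v$ with $|\zeta|\le\Lambda r/2$. Let $f=v_r$ and $\nu_f=\nu_r$, or $f=v_{\le r}$ and $\nu_f=\nu_*$. Let $g$ range over functions with frequencies $|\xi|\le2r$ and $|g|\le\phi*|f|$, where $\phi$ is fixed and $\|\phi\|_1\ls1$. Then
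\begin{equation}\label{far}
\int_J\sup_g\Big|\int\langle\cT(v)-\cT(z),g\rangle\,dx\Big|\,dt\ls\nu_*^2\,\nu_f\sum_{\kappa\ge\Lambda r/8}(r/\kappa)^{1/2}\nu_\kappa .
\end{equation}
To see this, write $\cT$ as a bounded trilinear map on $H$, symmetric in its first and third arguments. Apply $P_{\le\Lambda r/16}$ to both of these arguments. Then only frequencies $|\xi|\le\Lambda r/2$ of the second argument contribute, so these parts of $\cT(v)$ and $\cT(z)$ cancel. What remains is a sum over $\kappa\ge\Lambda r/8$ of terms $\cT(v_\kappa,v_{\le8\kappa},v_{\le\kappa})$, of the same terms with $v_{\le\kappa/2}$ in the last place, and of their analogues for $z$.

In such a term $v_\kappa\otimes\bar g$ has frequencies $\simeq\kappa$, and \eqref{bil} bounds its $L^2$ norm by $(r/\kappa)^{1/2}\nu_f\nu_\kappa$. The other pair can be projected to frequencies $\simeq\kappa$. By Lemma \ref{ten}(iii) and \eqref{bil}, it is then $O(\nu_*^2)$ in $L^2$ with the projective norm. This proves \eqref{far}.

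The estimate applies to all three sources. One takes $g=\varphi(\bn f)$, with $\varphi=P_r$ or $P_{\le r}$, or the analogous expressions with derivatives normalized by $r$.

\subsection{Proof of Lemma \ref{gap2}}
We choose dyadic $\Lambda_2\simeq A^C$ and $\Lambda_1\simeq\Lambda_2^C$, and then $\eps\le\Lambda_1^{-C}$, with large exponents.

\emph{Step 1: a uniform bound.} Take $\Lambda=\Lambda_1$, and let $z=P_{\zeta,\Lambda r}v$ come from a cell with $|\zeta|\le\Lambda r/2$. Since $J$ is $1$-good, \eqref{bil}, \eqref{near} and \eqref{far} give
\[
\mathcal E_r\ls\Lambda_1^C\eps^{1/2}\nu_*^2+\Lambda_1^{-1/2}\nu_*^4+\delta,\qquad\nu_*^2\ls A+\sup_r\mathcal E_r .
\]
On any subinterval we also have $\mathcal E_r\ls\|v\|_4^4+\|e\|_{4/3}\|v\|_4$, uniformly in $r$. So $\sup_r\mathcal E_r$ depends continuously on the interval. A continuity argument gives
\begin{equation}\label{unif}
\nu_*^2\ls A,\qquad\mathcal E_r\ls\theta_0^2,\qquad\theta_0:=A\Lambda_1^{-1/4}.
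\end{equation}
In particular $\cZ(0,1/2,J)\ls B(v_1,v_1)^2\ls A^2$. From now on we assume (a) or (b). Then $\nu_r\ls\theta_0$ for $2\le r\le K/2$.

\emph{Step 2: decay in the gap.} Let $\Lambda=\Lambda_2$ and $\Lambda_1\le r\le K/(2\Lambda_2)$. Write $z=v_{\le\Lambda r}=a+w$, with $a=v_{\le r/16}$. Put $\sigma=\sum_{r/16<\kappa\le\Lambda r}\nu_\kappa$, so that $\sigma\ls\theta_0\log\Lambda$. By \eqref{bil} and \eqref{unif},
\[
B(w,w)\ls(\Lambda r)^{1/2}\sigma^2,\qquad B(a,w)\ls r^{1/2}\theta_0\sigma,\qquad B(a,a)\ls r^{1/2}A^{1/2}\theta_0 .
\]
Here the piece $v_1$, which need not be small, is absorbed because $A^{1/2}r^{-1/4}\le\theta_0$.

Since $P_ra=0$ and $P_r\cG(a)=0$, the sources of the pair $(P_r(a+\tau w),P_r\cG(a+\tau w))$ are $O(\tau^2)$ as polynomials in real $\tau$. So only the terms of $\fB$ with at least two factors $w$ need to be estimated. From \eqref{near} and \eqref{far} we obtain
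\[
\nu_r^2\ls K^{-1}+\Lambda_2^CA^{1/2}\theta_0\sigma^2+A\nu_r\sum_{\kappa\ge\Lambda_2r/8}(r/\kappa)^{1/2}\nu_\kappa .
\]
Therefore
\[
\nu_r\ls K^{-1/2}+\big(\Lambda_2^CA^{1/4}\theta_0^{1/2}+A\Lambda_2^{-1/4}\big)\sum_{\kappa\ge r/16}\min(1,r/\kappa)^{1/4}\nu_\kappa .
\]
The coefficient is small, so Lemma \ref{env} applies with $\beta'=1/8$. We have $R\ge\Lambda_1^2\ge A$, and we take $C_1\ge1000$. It follows that
\begin{equation}\label{dust}
\sum_{\kappa\ge R/16}(R/\kappa)^{1/2}\nu_\kappa\ls A^{1/2}R^{-50}.
\end{equation}

\emph{Step 3: the truncated equation.} Let $f=v_{\le R}$. Then
\[
(i\partial_t+\Delta_x)f=\cF(f)+\mathbf E,\qquad\mathbf E=P_{\le R}(\cF(v)+e)-\cF(f).
\]
By \eqref{bil}, \eqref{sob} and Bernstein's inequality,
\begin{equation}\label{crude}
B(f,f)^2+\|f\|_{L^4_tL^8_x}^4\ls R^3,\qquad\|f\|_{L^\infty_tL^4_x}^2\ls RA,\qquad\|f\|_{L^\infty_{t,x}}^2\ls R^2A,\qquad\|f\|_{L^6_{t,x}}^6\ls R^5 .
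\end{equation}
From now on, inner products and sources are those of $L^2(\T)$. Put $z=v_{\le2^{10}R}$ and $a=v_{\le R/8}$. We have $P_{\le R}a=a$ and $P_{\le R}\cF(a)=\cF(a)$. So the sources of $(P_{\le R}z,P_{\le R}\cF(z))$ and of $(f,\cF(f))$ become equal when $z$ and $f$ are replaced by $a$. Their difference is therefore a sum of terms $\fB$ containing a factor $z-a$ or $f-a$. By \eqref{bil}, \eqref{near}, \eqref{far} and \eqref{dust}, the sources of $(f,\mathbf E)$ satisfy
\begin{equation}\label{E1}
[\fm]+[\fp]+[\fk]\ls R^{-40}.
\end{equation}

Call $g$ \emph{regular of degree $d$} if it is an average, against a measure of bounded mass, of bounded $d$-linear expressions in translates of $f$. For such $g$,
\begin{equation}\label{E2}
\int_J\Big|\int\langle\mathbf E,g\rangle\Big|\,dt\ls R^{-40}\quad(d=3),\qquad\int_J\Big|\int\langle P_{\le R}(\cF(v)+e),g\rangle\Big|\,dt\ls R^C\quad(d=3,5).
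\end{equation}
For the part $\cF(v)-\cF(z)$, bound all but one factor of $g$ in $L^\infty$ and use \eqref{far} and \eqref{dust}. The part $e$ is $O(R^C\delta)$. In the other terms, put four factors in $L^4_tL^8_x$, two in $L^\infty_tL^4_x$ and any others in $L^\infty$. For the first estimate, one of the four is $z-a$ or $f-a$, whose $L^4_tL^8_x$ norm is $O(A^{1/2}R^{1/4-50})$.

\emph{Step 4: the kinetic energy.} We claim that
\begin{equation}\label{kin}
\sup_{t\in J}\|\nabla_xf(t)\|_{L^2_xL^2_y}^2\ls R^{-38}.
\end{equation}
In case (a) this follows from \eqref{E1} and Bernstein's inequality, since $\cF(f)$ has no mass source.

Assume (b), and put $m=R^{200}$ and $\kappa=R^{-50}$. Split $\cF=\cF^{\rm sl}+\cF^{\rm fa}+\cF^{\rm hi}$. The last part contains the quadruples with $\max|j_i|>m$. Among the others, $\cF^{\rm sl}$ contains those with $|\tilde\omega|<1/K$, and $\cF^{\rm fa}$ those with $|\tilde\omega|>K$. By Lemma \ref{alg} all three are bounded on $H$, and the form of $\cF^{\rm hi}$ has norm $O(m^{-1/4})$ on $H\times H\times H\times H$.

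Let $\cN^\flat(f)$ be $\cF^{\rm sl}(f)$ with the multiplier $\chi((\xi_1-\xi_2)/\kappa)\chi((\xi_3-\xi_2)/\kappa)$ inserted. Put
\[
\cN=\cF^{\rm sl}-\cN^\flat,\qquad q=\int\langle\cN(f),f\rangle\,dx,\qquad\mathcal H=\tfrac12\|\nabla_xf\|_{L^2_xL^2_y}^2+\tfrac14q .
\]
On $\xi_4=\xi_1-\xi_2+\xi_3$, the coefficients of all these forms are invariant under $1\leftrightarrow3$ and $2\leftrightarrow4$. They are conjugated by $(1,3)\leftrightarrow(2,4)$. So $q$ is real, and $\cN(f)$ is the gradient of $q/4$. Also, in $\Im\int\langle\,\cdot\,,-\Delta f\rangle$ the symbol $|\xi_4|^2$ may be replaced by $\Omega/4$, where $\Omega=2(\xi_1-\xi_2)\cdot(\xi_3-\xi_2)$. We have
\[
\frac{d\mathcal H}{dt}=\frac14\dot q+\Im\int\big\langle\mathbf E+\cN^\flat(f)+\cF^{\rm hi}(f)+\cF^{\rm fa}(f),\,-\Delta f+\cN(f)\big\rangle\,dx ,
\]
where in $\dot q$ only the phases are differentiated. We show that each term has integral $O(R^{-40})$ over any subinterval of $J$.

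\begin{itemize}
\item For $\mathbf E$, use \eqref{E1} and \eqref{E2}.

\item In $\dot q$ the coefficients gain $|\tilde\omega|<1/K$. Write $1-\chi\chi=(1-\chi)+\chi(1-\chi)$. Each term is an average of forms in two pairs with frequencies $\gtrsim\kappa$. Lemma \ref{ten}(iii) gives $O(K^{-1}\kappa^{-1}R^3)$.

\item Consider $\cN^\flat$ against $\Delta f$. The factor $(\xi_3-\xi_2)\chi((\xi_3-\xi_2)/\kappa)$ comes from a measure of mass $O(\kappa)$, and $\xi_1-\xi_2$ is a derivative on a pair. Lemma \ref{ten}(iii) gives $O(\kappa R^3)$.

\item Consider $\cN^\flat$ against $\cN$. A pair projected to frequencies $O(\kappa)$ is $O(\kappa A)$ in $L^\infty_tL^2_x$, by Young's inequality. Put the other four factors in $L^4_tL^8_x$. This gives $O(\kappa AR^3)$.

\item For $\cF^{\rm hi}$, the proof of \eqref{near}, with $H$ in place of $H^s$, and \eqref{crude} give $O(m^{-1/4}R^5)$.

\item The terms with $\cF^{\rm fa}$ form a sum of $O(m^C)$ expressions $e^{it\varpi}X(t)$ with $|\varpi|\ge K/2$. Here $X$ is a quartic form in the components of $f$ with symbol $\Omega$, or a sextic form. Clearly $\sup|X|\ls R^C$, and we claim that $\int|X'|\,dt\ls(mR)^C$. In $X'$ the Laplacian gives a quartic form with symbol $\Omega^2$, bounded by Lemma \ref{ten}(iii), or a sextic form, bounded by \eqref{crude}. The other terms are covered by \eqref{E2}. Integration by parts in $t$ now gives $O((mR)^C/K)$, which suffices when $C_1$ is large.
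\end{itemize}

At time $t_0$ we have $\|\nabla_xf\|_{L^2_xH}^2\ls AK^{-2}+R^2K^{-1}$, and $|q|\ls\|f\|_{L^4_xH}^4\ls A\|\nabla_xf\|_{L^2_xH}^2$. Hence $\mathcal H\ls R^{-40}$ on $J$.

It remains to bound $q$ from below. The part coming from $\cN^\flat$ is $O(\kappa^2A^2)$, by Young's inequality again. Compare the form of $\cF^{\rm sl}$ with the sum over all quadruples with $\max|j_i|\le m$, taken with the extra factor $e^{-\tilde\omega^2}$. The difference is $O(K^{-2}R^2A^2)$. The latter sum is an average of fourth powers of $L^4$ norms, so it is nonnegative. Thus $q\ge-CR^{-40}$, and \eqref{kin} follows.

\emph{Step 5: conclusion.} The term $\cF(f)$ has no mass source. Its momentum source is $-\nabla p$, with $p=\frac12\langle\cF(f),f\rangle\ge0$. By Lemma \ref{vir}(ii), \eqref{E1} and \eqref{kin}, we have $B(f,f)^2\ls R^{-17}$ when $f$ is regarded as $L^2(\T)$-valued. With values in $H$ the bound is $R^3$. By interpolation, $B(f,f)^2\ls R^{-17/4+9/4}=R^{-2}$ with values in $H^s$. Since $P_{\zeta',1/2}v=P_{\zeta',1/2}f$ for $|\zeta'|\le R/2$, the lemma follows.\qed

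\subsection{Proof of Proposition \ref{large}}
Choose a dyadic $R_1\in[1/\eps,2/\eps]$, take $C_1$ to be an integer, and put
\[
K_1=R_1^{C_1},\qquad R_2=2K_1,\qquad K_2=R_2^{C_1},\qquad\delta=1/K_2 .
\]
Approximating $v$ in $L^4$ by band-limited functions shows that $I$ is $\lambda$-good for large $\lambda$. We go down through the dyadic scales, keeping a partition into $\lambda$-good intervals.

Let $J$ be $\lambda$-good and $t_0\in J$. By case (a) of Lemma \ref{gap2} with $R=R_1$, a cell $(\zeta,\lambda/2)$ has $\cZ\le\eps$ unless
\begin{equation}\label{heavy}
\mu_{t_0}\{|\xi-\zeta|\le K_1\lambda\}>1/K_1 .
\end{equation}
There are $O(AK_1^3)$ cells satisfying \eqref{heavy}, and $\cZ\ls A^2$ for each of them. So $J$ can be cut into at most $A^C$ intervals which are $\lambda/2$-good. We do this only if $J$ itself is not $\lambda/2$-good.

Call $\lambda$ \emph{exceptional} if some quadruple with all $|j_i|\le R_2^{200}$ has $\lambda^2/K_2\le|\omega|\le K_2\lambda^2$. At most $A^C$ dyadic scales are exceptional. Put
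\[
\Sigma(\lambda,t)=(\mu_t\otimes\mu_t)\{(\xi,\xi'):\lambda/K_2\le|\xi-\xi'|\le K_2\lambda\}.
\]
Suppose that $\lambda$ is not exceptional and that $\Sigma(\lambda,t_0)\le(K_1K_2)^{-1}$ for some $t_0\in J$. By averaging, every ball satisfying \eqref{heavy} contains a point which can serve as the center in case (b), with $R=R_2$. So $J$ is $\lambda/2$-good and is not cut.

For each $t$ we have $\sum_\lambda\Sigma(\lambda,t)\ls A^2\log K_2$. Hence a chain of nested intervals is cut at most $A^C$ times. By the counting principle, $I$ is a union of at most $\exp(A^C)$ intervals which are $\lambda$-good for every $\lambda$.

On such an interval, \eqref{sob} and Lemma \ref{inv} show that each Fourier coefficient of $v$ in $y$ has $L^4$ norm $O(\eps^c(1+\|v\|_{V^0}))$. Summing over $|j|\le m$ and using the $H$ norm for the other modes, we get
\[
\|v\|_{L^4_{t,x}H^s}\ls(m^3\eps^c+m^{-1/4})(1+\|v\|_{V^0}),\qquad\|v\|_{V^0}\ls A^{1/2}+\|v\|_{L^4_{t,x}H^s}^2\|v\|_{V^0}.
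\]
Take $m$ to be a small power of $1/\eps$. A continuity argument gives $\|v\|_4\ls\|v\|_{V^0}\ls A^{1/2}$. Summing over the intervals completes the proof.\qed

\section{Resonant approximation and proof of the main theorem}

We return to a solution $u$ of \eqref{nls}, regarded as $L^2_y$-valued, and to the projections of Section 2. Put
\[
\mathfrak M(J)=\int_J\Big(\|u\otimes\bar u\|_{\dot H^{1/2}_x}^2+\int_{\R^2}\|u^h\otimes\bar u\|_{\dot H^{1/2}_x}^2\langle h\rangle^{-3}dh\Big)dt .
\]
This quantity is additive in $J$. By \eqref{sob} and \eqref{mor}, $\|u\|_{Y(J)}^4\ls\mathfrak M(J)\ls A^2$.

\begin{lemma}\label{boot}
There are constants $a$ and $C_0$ such that the following holds with $S=2\exp(A^{C_0})$. If $J$ is compact, $\|u\|_{W(J)}\le S$ and $\mathfrak M(J)\le S^{-a}$, then $\|u\|_{W(J)}\le S/2$.
\end{lemma}

\begin{proof}
No constant below depends on $C_0$, and we may assume that $S\ge A$ is large. By Proposition \ref{high}, it suffices to show that $\|u_{\le N_0}\|_{W(J)}\le\exp(A^C)$. This is clear if $|J|\le1$, so let $|J|\ge1$. By \eqref{VW}, $\|u\|_{V^1}\ls S^3$. Take a dyadic $\nu\simeq S^b$ and put $\mu=\nu^2$. We choose first $b$, and then $a$, to be large.

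\emph{Step 1: truncation.} Let $P=P_{\le\mu}$. We claim that
\begin{equation}\label{trunc}
\|PF(u)-F(Pu)\|_{L^{4/3}_{t,x}H}\ls\nu^{-c}S^C .
\end{equation}
By \eqref{tri}, replacing $u$ by $u_{\le\nu^3}$ costs $O(\mu S^3\nu^{-3})$. Write $u_{\le\nu^3}=l+g$ with $l=u_{\le\nu}$, so that $Pu=l+Pg$. Corollary \ref{ref} gives $\|g\|_W\ls\nu^{-c}S^3$. Now expand in powers of $g$.

The term of degree zero vanishes, since $PF(l)=F(l)$. The terms of degree two and three obey \eqref{trunc} by \eqref{tri}, with the differentiated factor in $L^\infty_tL^2$. The linear terms are the commutators $2[P,|l|^2]g$ and $[P,l^2]\bar g$. The kernel of $P$ has first moment $O(1/\mu)$. Also $\|\nabla^kl\|_W\ls\nu^kS$ for $k\le2$, and $\|g\|_{\infty,2,2}\ls A^{1/2}/\nu$. So the commutators are $O(\nu\mu^{-1}S^3)$ in $L^{4/3}_{t,x}H$. This proves \eqref{trunc}.

\emph{Step 2: normal form.} Let $f=e^{-it\Delta_y}Pu$ and $\omega_0=S^{-20}$. Up to the error \eqref{trunc},
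\[
(i\partial_t+\Delta_x)f=\cF(f)+\sum(1-\psi)e^{it\omega}f_{j_1}\bar f_{j_2}f_{j_3}e_{j_4},
\]
where the sum has $O(\mu^6)$ terms. Choose $\omega_1=\mu^{-C}$ so small that the terms with $|\omega|\le\omega_1$ are $O(S^{-10})$ in $L^{4/3}_{t,x}H$. This is possible because $1-\psi\le(\omega/\omega_0)^2$.

Put $\theta=\omega_1/(100\mu)$. In each remaining term, split the product $\bar f_{j_2}f_{j_3}$ with the multiplier $\chi(D_x/\theta)$. The tensor $Pu\otimes\overline{Pu}$ is an average of translates of $u^h\otimes\bar u$, with a density $O(\mu^2\langle h\rangle^{-3})$ in $h$. So the high-frequency part of the product is $O(\mu^C\mathfrak M(J)^{1/2})$ in $L^2_{t,x}$. Its total contribution is $O(\mu^CS^{3-a/2})$ in $L^{4/3}_{t,x}H$.

In the low-frequency part, $|\Omega|\le\omega_1/2$, where $\Omega=2(\xi_1-\xi_2)\cdot(\xi_3-\xi_2)$. Let $\Phi$ be the sum of these parts, each with the additional multiplier $(\omega+\Omega)^{-1}$. After a cutoff to $|\xi_i|\le4\mu$, the symbols come from measures of mass $O(\mu^C)$. The expression $(i\partial_t+\Delta_x)\Phi$ equals minus the low-frequency part, plus terms in which one factor $f$ is replaced by $(i\partial_t+\Delta_x)f$. This last function is $O(S^3)$ in $L^{4/3}_{t,x}L^2_y$, by \eqref{tri}.

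The function $t\mapsto\|f(t)\|_{L^8_xL^2_y}$ has Lipschitz constant $O(\mu^C)$ and $L^4(J)$ norm $O(S^{-a/4})$. Since $|J|\ge1$, Bernstein's inequality gives $\|f\|_{\infty,\infty,2}\ls\mu^CS^{-a/5}$. Use this for two factors. Then $\Phi$ is $O(\mu^CS^{-a/5})$ in $L^q_tL^r_xH$ for the admissible pairs with $q=\infty,4,8/3$. The terms containing $(i\partial_t+\Delta_x)f$ obey the same bound in $L^{4/3}_{t,x}H$, and so does $\cF(f+\Phi)-\cF(f)$.

\emph{Step 3: conclusion.} For $b$ and $a$ large, $v=f+\Phi$ therefore satisfies
\[
(i\partial_t+\Delta_x)v=\cF(v)+e,\qquad\|v\|_{L^\infty_tL^2_xH}^2\ls A,\qquad\|v\|_{L^4_{t,x}H}\ls S^3,\qquad\|e\|_{L^{4/3}_{t,x}H}\ls S^{-10}.
\]
For $C_0$ large, Proposition \ref{large} applies with $CA$ in place of $A$. It gives $\|v\|_{L^4_{t,x}H}\le\exp(A^C)$. By \eqref{str}, we have $\|f\|_{8/3,8,2}\le\exp(A^C)$. Finally $\|u_{\le N_0}\|_W\ls N_0\|f\|_{8/3,8,2}$, by Bernstein's inequality.
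\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $I$ be a compact subinterval of the lifespan. Cut it into $O(A^2S^a)$ intervals on which $\mathfrak M\le S^{-a}$. By Lemma \ref{boot} and continuity, $\|u\|_W\le S$ on each of them. Hence
\[
\|u\|_{W(I)}\ls(A^2S^a)^{3/8}S\le\exp(A^C),
\]
uniformly in $I$. By the local theory of Section 3, $u$ is global and scatters. The bounds in $V^1$ and $Z$ follow from \eqref{VW}.
\end{proof}

\end{document}
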